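\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\Me}{\mathrm{Me}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[Low-valence subcomplexes of graph-complexes]{A vanishing theorem for hairy graph-complexes and Merkulov's quasi-isomorphism conjecture}
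\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Merkulov conjectured that Kontsevich's graph-complex is quasi-isomorphic to its largest subcomplex supported on graphs with vertices of valence three and four. We prove this for the complex of connected graphs, in both parities, with any number of hairs and with coefficients in any local system. We also prove it for the quotient by graphs with a cut vertex. The main step is a vanishing theorem: when a hairy graph-complex is filtered by the number of vertices of odd valence, each graded piece has homology in a single degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Overview}
Kontsevich's graph-complex $\GC_d$ \cite{Ko} is spanned by connected graphs with vertices of valence $\geq 3$, oriented in a way that depends on the parity of $d$. We use the version whose differential $\partial$ contracts edges. For a complex $X$ spanned by graphs, let $X^\Me$ be the subcomplex of those $x$ for which both $x$ and $\partial x$ are combinations of graphs with vertices of valence $\leq4$.

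\begin{conjecture}[Merkulov; see \cite{BW,An}]\label{c:merkulov}
The inclusion $\GC_d^\Me\hookrightarrow\GC_d$ is a quasi-isomorphism.
\end{conjecture}

The conjecture concerns relations as well as generators: a cycle of low valence that bounds should bound a chain of low valence. Brun and Willwacher \cite{BW} tested it by computer up to loop order $10$. Andersson \cite{An} found explicit representatives of low valence for the wheel classes. Merkulov \cite{Me} has constructed other small models of $\GC_d$, but these consist of directed graphs.

The two references state the conjecture for different complexes. In \cite{An} all connected graphs are allowed, while in \cite{BW} the graphs are simple and have no cut vertex. The passage from $X$ to $X^\Me$ need not preserve quasi-isomorphisms, so these are different statements. We prove the first for all $d$. We prove the second for even $d$, and for odd $d$ when multiple edges are retained. The proof passes through graphs with hairs, and so the result extends to them.

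\subsection{Main results}
Let $C(g,s;M)$ be the complex of connected graphs of loop order $g$ with $s$ labeled hairs and coefficients in a local system $M$ of $\Q$-vector spaces, see Section~\ref{s:complexes}. We always assume $2g-2+s>0$. For $s=0$ the local systems $\Q$ and $\det\HH_1$ give $\GC_d$ with $d$ even and odd respectively.

\begin{theorem}\label{t:main}
For all $g$, $s$ and $M$, the inclusion $C(g,s;M)^\Me\hookrightarrow C(g,s;M)$ is a quasi-isomorphism. In particular, Conjecture~\ref{c:merkulov} holds for every $d$.
\end{theorem}

Let $\GC_d^\irr$ be the quotient of $\GC_d$ by the graphs with a loop or a cut vertex.

\begin{theorem}\label{t:irr}
For every $d$, the inclusion $(\GC_d^\irr)^\Me\hookrightarrow\GC_d^\irr$ is a quasi-isomorphism.
\end{theorem}

For even $d$, graphs with a multiple edge vanish by symmetry, so Theorem~\ref{t:irr} is exactly the conjecture of \cite[Section~2.1]{BW}. For odd $d$, that paper also sets multiple edges to zero. We do not prove the conjecture for this further quotient.

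Both theorems rest on a stronger property of graphs with hairs. Write $\partial=\partial_0+\partial_1$, where $\partial_1$ contracts the edges whose two ends have odd valence and $\partial_0$ contracts the others. Then $\partial_0$ preserves the number of internal vertices of odd valence, and $\partial_0^2=0$.

\begin{theorem}\label{t:pure}
If $s\geq1$, then for every $M$ the homology of $(C(g,s;M),\partial_0)$ is concentrated on graphs with internal vertices of valence $3$ and $4$. It is therefore equal to $C(g,s;M)^\Me$.
\end{theorem}

For instance, the complex of hairy graphs in which all internal valences are even has homology only in its top degree. For trees this is the Koszul property of the operad of Lie $3$-algebras of Hanlon and Wachs \cite{HW}.

Arone and Turchin \cite{AT} showed that for $n\geq2m+2$ the rational homotopy of the space $\overline{\mathrm{Emb}}_c(\R^m,\R^n)$ of long embeddings modulo immersions is the homology of a hairy graph-complex $\mathcal E^{m,n}_\pi$. Its differential $\delta$ expands vertices. Apart from the graph with no internal vertex, its summands are dual to the $\Sigma_s$-coinvariants of the complexes $C(g,s;M)$, twisted by a sign and regraded. Dualizing Theorem~\ref{t:main} gives the following.

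\begin{corollary}
Let $n\geq 2m+2$, and let $I\subset\mathcal E^{m,n}_\pi$ be spanned by the graphs with a vertex of valence $\geq5$. Then
$$\Q\otimes\pi_*\overline{\mathrm{Emb}}_c(\R^m,\R^n)\simeq\HH\bigl(\mathcal E^{m,n}_\pi/(I+\delta I)\bigr).$$
\end{corollary}

In the same way, for $g\geq2$ the complex $C(g,s;\Q)^\Me$ computes the top weight cohomology of $\mathcal M_{g,s}$, by \cite{CGP}.

\subsection{The idea behind Theorem~\ref{t:pure}}
The method is adapted from \cite{AT}. There, derived maps between modules over the category of surjections are computed in two ways. One uses graphs with external vertices of arbitrary valence, where filtering by the total external valence cuts these vertices open and produces hairy graphs. The other uses a Koszul complex of bicolored graphs, in which edges of the second color serve to merge external vertices.

We combine these two devices, allowing only even valences. One vertex of a graph is replaced by a row of vertices joined by red edges. Cutting the whole row open gives smaller hairy graphs. Cutting open only the part of the row that is disconnected from the hairs does the same for the rows of length $\geq2$. Comparing the two computations controls the rows of length one, and hence the original complex. The induction changes the coefficients, so arbitrary local systems are needed even to prove the conjecture for $\GC_d$.

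Several auxiliary arguments are known in other settings. Pulling a marked vertex out along a new edge is a standard contracting homotopy \cite{LV,Wi}, and it removes cut vertices in \cite{CGV}. Trading marked points on a graph for a local system is the point of view of Turchin and Willwacher \cite{TW}. The splitting obtained by marking a vertex is a variant of the splitting of the complex with one hair used there and in \cite{Wi}.

\subsection{Outline, section by section}
Section~\ref{s:complexes} defines the complexes and their filtration by excess. In Section~\ref{s:hairs} we prove Theorem~\ref{t:pure}, which gives Theorem~\ref{t:main} for $s\geq1$. In Section~\ref{s:closed} we deduce the case $s=0$ from the case $s=1$. In Section~\ref{s:irr} we prove Theorem~\ref{t:irr}. The point there is to remove only those end blocks that can arise from graphs of low valence.

\section{Graph-complexes}\label{s:complexes}

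\subsection{Graphs and local systems}
A \emph{graph} is a finite CW-complex of dimension $\leq 1$. It may be empty or disconnected, and it may have loops and multiple edges. Let $S$ and $\Pi$ be finite sets. The objects of the category $\calG(S,\Pi)$ are graphs $\Gamma$ with an injective map from $S$ and an arbitrary map from $\Pi$ to the set of vertices. A morphism contracts a forest, no tree of which contains two vertices of $S$, and identifies the result with the target.

The elements of $\Pi$ are called \emph{pins}. \emph{Each pin adds $2$ to the valence of the vertex carrying it.} Pins will be applied only in Section~\ref{s:irr}, and we write $\calG(S)$ when there are none.

A \emph{local system} is a functor $M$ from $\calG(S,\Pi)$ to $\Q$-vector spaces that sends every morphism to an isomorphism. Any condition on graphs that is invariant under the morphisms, such as connectedness, can be imposed by setting $M=0$ where it fails.

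Given a family of graphs and a rule saying which edges are \emph{contractible}, we form
\begin{equation}\label{eq:complex}
\bigoplus_{[\Gamma]}\bigl(M(\Gamma)\otimes\det E(\Gamma)\bigr)_{\Aut\Gamma}.
\end{equation}
Here $\det E(\Gamma)$ is the top exterior power of the vector space spanned by the edges. The differential $\partial$ is the sum of the contractions of the contractible edges, each edge being first moved to the front of the orientation and then erased. In all our examples, two edges can be contracted in one order exactly when they can be contracted in the other, so $\partial^2=0$.

For $C(g,s;M)$ we take $S=\{1,\dots,s\}$, no pins, and connected graphs of loop order $g$. The vertices of $S$ are univalent and are called \emph{external}. Their edges are the \emph{hairs}. The other vertices are \emph{internal} and have valence $\geq3$. The contractible edges are those joining two distinct internal vertices.

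Loops are often excluded from $\GC_d$, but this does not affect Theorem~\ref{t:main}. For odd $d$, graphs with a loop vanish by symmetry. For even $d$, the graphs with and without loops span complementary subcomplexes, because graphs with a multiple edge vanish.

\subsection{The excess filtration}
Let $o(\Gamma)$ be the number of internal vertices of odd valence. Define the \emph{excess} of $\Gamma$ by
$$h(\Gamma)=\sum_{v\text{ internal}}\Bigl(\Bigl\lceil\frac{\val v}2\Bigr\rceil-2\Bigr).$$
If all internal valences are $\geq3$, then $h\geq0$, with equality exactly when they are all $3$ or $4$. The operator $\partial_0$ raises $h$ by one and preserves $o$. The operator $\partial_1$ preserves $h$ and lowers $o$ by two. In particular, in each of our complexes
\begin{equation}\label{eq:ho}
h=\tfrac12\,o-|E|+\text{const}.
\end{equation}

By a \emph{filtered complex} we mean a complex $X$ with a finite increasing filtration of its underlying graded space such that $\partial X_{\leq h}\subset X_{\leq h+1}$. Our examples are filtered by excess, and subquotients carry the induced filtration. The differential induces $\partial_0\colon\gr_hX\to\gr_{h+1}X$. We write $\HH^h(X)$ for the homology of $\partial_0$ at $\gr_hX$. The next differential $\partial_1$ of the spectral sequence makes each $\HH^h(X)$ a complex. A short exact sequence of filtered complexes that stays exact after applying $\gr$ is called \emph{strict}. It gives a long exact sequence of the complexes $\HH^h$. Put
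$$\tau_hX=\{x\in X_{\leq h}:\partial x\in X_{\leq h}\}.$$
For the complexes in Theorems~\ref{t:main} and~\ref{t:irr} one has $X^\Me=\tau_0X$.

\begin{lemma}\label{l:decalage}
(i) If $\HH^h(X)$ is $\partial_1$-acyclic for all $h\geq1$, then $\tau_0X\hookrightarrow X$ is a quasi-isomorphism.

(ii) If $X$ has a contracting homotopy that preserves the filtration, then every $\HH^h(X)$ is $\partial_1$-acyclic.
\end{lemma}

\begin{proof}
The subcomplexes $\tau_hX$ form Deligne's d\'ecalage of the filtration, and the natural map $\tau_hX/\tau_{h-1}X\to(\HH^h(X),\partial_1)$ is a quasi-isomorphism \cite[1.3.3--1.3.4]{De}. This gives (i). In (ii), the identity $\partial\sigma=\id-\sigma\partial$ shows that the homotopy $\sigma$ preserves each $\tau_hX$. So these subcomplexes are acyclic, and so are their successive quotients.
\end{proof}

\section{Graphs with hairs}\label{s:hairs}

\subsection{Complexes with stops}
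We prove Theorem~\ref{t:pure} in a form suited to induction. Divide $S$ into \emph{external vertices}, \emph{even stops} and \emph{odd stops}, and call the vertices outside $S$ \emph{ordinary}. A graph in $\calG(S,\Pi)$ is \emph{admissible} if
\begin{itemize}
\item external vertices are univalent and carry no pins, and every connected component contains an external vertex;
\item even stops have even valence $\geq2$, and odd stops have odd valence $\geq3$;
\item ordinary vertices have even valence $\geq4$.
\end{itemize}
An edge is contractible if it is not a loop, has no external end, and has at least one ordinary end. The \emph{size} of an admissible graph is $\nu=\sum(\val v-2)$, summed over the non-external vertices. It is preserved by contractions.

Let $K(S,\Pi;M)$ be the complex \eqref{eq:complex} of admissible graphs of a fixed size. We grade it by
$$h=\tfrac12\sum_{v\text{ non-external}}(\val v-\mu_v),$$
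where $\mu_v=2$, $3$ or $4$ is the least valence allowed at $v$. The differential raises $h$ by one. We call a complex graded in this way \emph{pure} if its homology is concentrated in $h=0$.

\begin{theorem}\label{t:K}
Every complex $K(S,\Pi;M)$ is pure.
\end{theorem}

Labeling the internal vertices of odd valence turns them into odd stops. Thus the summand of $(C(g,s;M),\partial_0)$ with $o$ such vertices is the space of $\Sigma_o$-coinvariants of a complex $K$, and the two meanings of $h$ agree. So Theorem~\ref{t:K} implies Theorem~\ref{t:pure}, also for graphs with pins. By Lemma~\ref{l:decalage}(i) it implies Theorem~\ref{t:main} for $s\geq1$. The rest of this section proves Theorem~\ref{t:K}.

\subsection{Forgetting an even stop}

\begin{lemma}\label{l:stop}
Let $x\in S$ be an even stop and $S'=S\setminus x$. There is a local system $N$ on $\calG(S',\Pi)$ and a quasi-isomorphism $K(S',\Pi;N)\to K(S,\Pi;M)$ that preserves $h$ and the size.
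\end{lemma}

\begin{proof}
Let $\Gamma\in\calG(S',\Pi)$ be a graph each of whose components meets $S'$. For an edge $e$, let $\Gamma_e$ be obtained by subdividing $e$ with the vertex $x$, and let $\mathrm{or}(e)$ be the determinant of the set of its two halves. For a vertex $v\notin S'$, let $\Gamma_v$ be obtained by labeling $v$ with $x$. Contracting a half of $e$ defines a two-term complex
$$T(\Gamma)=\Bigl(\bigoplus_eM(\Gamma_e)\otimes\mathrm{or}(e)\longrightarrow\bigoplus_{v\notin S'}M(\Gamma_v)\Bigr).$$
Its differential is surjective, by induction on the distance from $v$ to $S'$. Let $N(\Gamma)$ be its kernel. On the remaining graphs put $N=0$.

A morphism $\Gamma\to\Gamma'$ induces a chain map $T(\Gamma)\to T(\Gamma')$. It kills the summands of the contracted edges and of the vertices sent into $S'$, and it is given by $M$ on the other summands. For the contraction of a single edge $f$ this map is surjective. Its kernel consists of $M(\Gamma_f)$ mapping isomorphically onto one copy of the same space. So the map is a quasi-isomorphism, and $N$ is a local system.

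Now take an admissible graph for $S$ and forget $x$. If $x$ has valence $\geq4$, it becomes ordinary. If it is bivalent, we erase it and join its two edges. So the admissible graphs for $S$ are the $\Gamma_e$ and the $\Gamma_v$, with $\Gamma$ admissible for $S'$ and $v$ ordinary, and $h(\Gamma_e)=h(\Gamma)$. Filter $K(S,\Pi;M)$ by $h(\Gamma)$. The associated graded complex is the sum of the complexes $(T(\Gamma)\otimes\det E(\Gamma))_{\Aut\Gamma}$. The kernels of their differentials form the subcomplex $K(S',\Pi;N)$, whose inclusion is therefore a quasi-isomorphism.
\end{proof}

\subsection{A complex of bicolored graphs}
For a nonempty set $H$ with $2j$ elements, let $B(H)$ be spanned by the ordered partitions of $H$ into nonempty blocks of even cardinality. A partition with $k$ blocks has degree $h=j-k$. The differential is the alternating sum of the mergers of two consecutive blocks.

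This is the augmented chain complex of the poset of proper nonempty even subsets of $H$. That poset is a rank selection of a Boolean lattice, so it is shellable \cite[Theorem~4.1]{Bj} and has reduced homology only in its top dimension. Hence $B(H)$ is pure.

\begin{proposition}\label{p:even}
If there are no stops and no pins, then $K=K(S,\emptyset;M)$ is pure.
\end{proposition}

\begin{proof}
We use induction on the size $\nu$, for all $S$ and $M$ at once. For $\nu=0$ there are no ordinary vertices, and there is nothing to prove. Let $\nu>0$. By Lemma~\ref{l:stop} and the induction hypothesis,
\begin{equation}\label{eq:induction}
\text{\emph{every complex of size $<\nu$ without odd stops and pins is pure.}}
\end{equation}

Let $K^\bullet$ be the complex of admissible graphs with one ordinary vertex marked. The map $\Gamma\mapsto\sum_v(\val v-2)(\Gamma,v)$ is a chain map $K\to K^\bullet$, because $\val-2$ is additive under contraction. Its composite with the map forgetting the mark is multiplication by $\nu$. So it suffices to show that $K^\bullet$ is pure.

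Define a larger complex $\calW$. A generator is a graph $\Gamma$, whose edges we call \emph{black}, with an ordered sequence of $k\geq1$ distinct non-external vertices $x_1,\dots,x_k$, called \emph{letters}. We join $x_i$ to $x_{i+1}$ by an additional \emph{red} edge. Valences and connected components will always refer to black edges. We require the letters to have even valence $\geq2$, and the graph $\overline\Gamma$ obtained by identifying them to be admissible of size $\nu$. The coefficient space is $M(\overline\Gamma)$, and the orientation involves the edges of both colors.

The differential contracts the red edges, and those black edges that are contractible in $\overline\Gamma$. We grade $\calW$ by $h$, counting the letters as even stops. Both kinds of contraction raise $h$ by one. The generators with $k=1$ span a subcomplex $\calW_1$, which is $K^\bullet$ with $h$ raised by one.

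\smallskip
\emph{The complex $\calW$ is pure.} Filter it by the total valence of the letters. In the associated graded complex, black edges at a letter are not contracted. Let $H$ be the set of black half-edges at the letters. Detach them, and end each in a new external vertex. This gives an admissible graph of size $\nu-|H|+2<\nu$. The original generator is recovered from this graph and an ordered partition of $H$ into even blocks. So the associated graded complex is a sum of complexes
$$\bigl(K(S\sqcup H,\emptyset;M')\otimes B(H)\bigr)_{\Sigma_H},$$
where $M'$ is obtained from $M$ by gluing the vertices of $H$ together. Both factors are pure, the first by \eqref{eq:induction}.

\smallskip
\emph{The quotient $\calW/\calW_1$ is pure.} Let $\Gamma_0$ be the union of the components of $\Gamma$ that contain an external vertex. It contains at least one letter, since $\overline\Gamma$ is admissible. Filter by
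$$\nu_0=\sum_{v\in\Gamma_0\text{ non-external}}(\val v-2).$$
This number is unchanged by black contractions, and by red contractions between two letters outside $\Gamma_0$. Contracting a red edge with an end in $\Gamma_0$ increases it by at least $2$. So in the associated graded complex the letters in $\Gamma_0$ behave as even stops.

The letters outside $\Gamma_0$ form maximal runs of consecutive letters. Filter once more, by the total valence of these letters. Let $H_1,\dots,H_l$ be the sets of black half-edges at the runs, and detach them as before. Every component of the resulting graph has an external vertex: an old one if it lies in $\Gamma_0$, and a new one otherwise. If $a\geq1$ letters lie in $\Gamma_0$, the resulting graph has size
$$\nu-2(a-1)-|H_1|-\dots-|H_l|.$$
This is less than $\nu$ unless $a=1$ and $l=0$, which is exactly the case of $\calW_1$.

So the associated graded complex of $\calW/\calW_1$ is a sum of complexes
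$$\bigl(K(S'',\emptyset;M'')\otimes B(H_1)\otimes\dots\otimes B(H_l)\bigr)_{\Sigma_{H_1}\times\dots\times\Sigma_{H_l}},$$
one for each arrangement of stops and runs in a row. Here $S''$ consists of $S$, the new external vertices and the $a$ even stops. The local system $M''$ is obtained from $M$ by gluing together all the vertices of $S''\setminus S$. It is set to zero unless the components meeting $S$ contain all the stops and none of the new external vertices. All factors are pure, the first again by \eqref{eq:induction}.

\smallskip
The exact sequence $\HH^{h-1}(\calW/\calW_1)\to\HH^h(\calW_1)\to\HH^h(\calW)$ now gives $\HH^h(\calW_1)=0$ for $h\geq2$. Hence $K^\bullet$ is pure.
\end{proof}

\subsection{Odd stops and pins}

\begin{proof}[Proof of Theorem~\ref{t:K}]
We use induction on the number of odd stops. By Lemma~\ref{l:stop} we may assume that there are no even stops.

Suppose first that there are no odd stops either. Take off one pin, and declare the vertex that carried it to be an even stop. This changes neither the complex nor its grading. Lemma~\ref{l:stop} then removes the new stop. Repeating this for every pin reduces the claim to Proposition~\ref{p:even}.

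Now let $x$ be an odd stop. Set $M=0$ on the graphs with a component containing no external vertex, which does not change $K=K(S,\Pi;M)$. Let $K^+$ be the complex with the same local system in which $x$ is declared external and the size is larger by one. Let $K^{++}\subset K^+$ be the subcomplex spanned by the graphs in which the hair of $x$ does not end at an ordinary vertex.

Contracting the hair of $x$ identifies $K^+/K^{++}$ with $K$. Indeed, an ordinary vertex of valence $2j$ carrying this hair becomes an odd stop of valence $2j-1$, with the same contribution to $h$. The contractions that merge this vertex with another stop are zero on both sides.

In $K^{++}$ the hair of $x$ ends at some $y\in S$, and the complex splits according to $y$. If $y$ is an odd stop, we delete the hair and declare $y$ an even stop. If $y$ is external, the hair is a whole component, and we delete it. In both cases $h$ is unchanged. The new local system is obtained from $M$ by putting the hair back. Every remaining component has an external vertex, by our convention on $M$.

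Thus $K^+$ and the summands of $K^{++}$ have fewer odd stops than $K$, and they are pure. The exact sequence $\HH^h(K^+)\to\HH^h(K)\to\HH^{h+1}(K^{++})$ finishes the proof.
\end{proof}

\section{Graphs without hairs}\label{s:closed}

Theorem~\ref{t:K} needs a hair in every component. Without hairs we show instead that the groups $\HH^h$, $h\geq1$, are acyclic under $\partial_1$.

Let $g\geq2$ and $C=C(g,0;M)$. Let $P$ be the complex of connected graphs of loop order $g$ with one marked vertex $*$ of valence $\geq1$, all other vertices having valence $\geq3$. Every edge that is not a loop is contractible. The local system is pulled back from $M$ by forgetting the mark. We filter $P$ by excess, counting $*$ as internal, so that it contributes $-1$ when its valence is $1$ or $2$.

The graphs with $\val*\geq2$ span a subcomplex $P^\circ$. Let $P^1$ be the span of the other graphs. The quotient $P/P^\circ$ is $C(g,1;M)$ with the excess lowered by one.

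Define $\sigma\colon P\to P$ to be zero on $P^1$. On $P^\circ$, it attaches a new edge at $*$, puts this edge first in the orientation, and moves the mark to its free end. Then
\begin{equation}\label{eq:sigma}
\partial\sigma+\sigma\partial=\id.
\end{equation}
Indeed, on $P^\circ$ the contraction of the new edge gives the identity, and on $P^1$ the operator $\sigma$ undoes the contraction of the edge at $*$. All other terms cancel in pairs. Since $\lceil(a+1)/2\rceil-1\leq\lceil a/2\rceil$, the homotopy $\sigma$ does not increase the excess.

\begin{lemma}\label{l:closed}
Let $J\subset P$ be a subcomplex preserved by $\sigma$, such that $J=J^\circ\oplus J^1$ with $J^\circ\subset P^\circ$ and $J^1\subset P^1$. Suppose that $\HH^h(P/(P^\circ+J))=0$ for $h\geq0$. Then $\tau_0(P^\circ/J^\circ)\hookrightarrow P^\circ/J^\circ$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The sequence $0\to P^\circ/J^\circ\to P/J\to P/(P^\circ+J)\to0$ is strict, because it splits as a sequence of filtered vector spaces. So $\HH^h(P^\circ/J^\circ)\simeq\HH^h(P/J)$ for $h\geq1$, compatibly with $\partial_1$. The right-hand side is acyclic by \eqref{eq:sigma} and Lemma~\ref{l:decalage}(ii). Now apply Lemma~\ref{l:decalage}(i).
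\end{proof}

Define
\begin{equation}\label{eq:transfer}
t\colon C\to P^\circ,\quad t(\Gamma)=\sum_v(\val v-2)(\Gamma,v),\qquad\qquad\pi\colon P^\circ\to C,
\end{equation}
where $\pi$ forgets the mark if $\val*\geq3$ and is zero if $\val*=2$. Both maps preserve the filtration, and $\pi t=(2g-2)\,\id$.

The map $t$ is a chain map, as in Proposition~\ref{p:even}. So is $\pi$: if $*$ subdivides an edge $e$, then the contractions of the two halves of $e$ enter with opposite signs and induce the same map under $M$. When $e$ is not a loop, these two contractions become equal after $e$ is contracted. A loop is reduced to this case by first expanding its vertex.

\begin{proof}[Proof of Theorem~\ref{t:main} for $s=0$]
By Theorem~\ref{t:pure}, Lemma~\ref{l:closed} applies with $J=0$. The maps \eqref{eq:transfer} make $\tau_0C\hookrightarrow C$ a retract of the quasi-isomorphism $\tau_0P^\circ\hookrightarrow P^\circ$.
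\end{proof}

\section{Graphs without cut vertices}\label{s:irr}

In this section $M$ is $\Q$ or $\det\HH_1$. Both are multiplicative under gluing two graphs at a vertex, and we drop $M$ from the notation. We will apply Lemma~\ref{l:closed} to a subcomplex $J$ of graphs with a cut vertex. We choose $J$ small enough for Theorem~\ref{t:pure} to survive in the quotient.

\subsection{End blocks}
A \emph{block} of a graph is a loop, a bridge, or a maximal connected subgraph with at least two edges and with no loop or cut vertex. Thus $\GC^\irr_d$ is spanned by the graphs that consist of one block.

A \emph{based block} is a block of positive loop order with a distinguished vertex, the \emph{base}, such that all other vertices have valence $\geq3$. Let $Y_j$ be the complex of based blocks of loop order $j$. Its differential contracts edges and discards the graphs that are no longer blocks. For a based block, let $b\geq2$ be the valence of the base. Let $u$ be the number of other vertices of odd valence, so that $b\equiv u \pmod 2$.

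Call a based block \emph{small} if all its vertices, including the base, have valence $\leq4$. Let $Y'_j\subset Y_j$ be the subcomplex spanned by the small blocks and their differentials. Below, $Z$ stands for either of the families $Y$ and $Y'$.

A based block is an \emph{end block} of a graph if it is a block of that graph, and its vertices other than the base meet no other edge, are unmarked, and carry no pins. We will use the following observation.

\begin{lemma}\label{l:cut}
Let $L$ be a block of positive loop order, and let $e$ be an edge, not a loop, such that $L/e$ is not a block. Then $L/e$ is a wedge, at the new vertex $w$, of at least two blocks of smaller positive loop order. If all valences in $L$ are $\leq4$, these blocks, based at $w$, are small.
\end{lemma}

\begin{proof}
The contraction creates no bridge, and no cut vertex other than $w$. If all valences in $L$ are $\leq4$, then $\val w\leq6$. Each block of $L/e$ uses at least two half-edges at $w$, hence at most four.
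\end{proof}

Let $R(g,r)$ be defined like $C(g,1)$, but for graphs with $r$ labeled pins on internal vertices. We assume $r\geq2$ if $g=0$. Let $R_j(g,r)$ be its quotient by the graphs with an end block decorated by $Z_i$ for some $i\leq j$. More precisely, we divide by the images of the maps that glue an element of $Z_i$ to a graph at an additional pin, and then erase this pin. When $r=0$ we always assume $j<g$.

To see that we divide by a subcomplex, write $\Gamma\vee L$ for the glued graph. If $L$ is small, Lemma~\ref{l:cut} gives
\begin{equation}\label{eq:glue}
\partial(\Gamma\vee L)=\partial\Gamma\vee L\pm\Gamma\vee\partial L+(\text{graphs with a small end block of lower loop order}).
\end{equation}
So for $Z=Y'$ we are dividing by the graphs with a small end block of loop order $\leq j$ and by their differentials. Applying $\partial$ to \eqref{eq:glue} shows that gluing along $Y'_j$ is a chain map into $R_{j-1}(g,r)$. For $Z=Y$ the same holds with the word ``small'' deleted.

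\subsection{A Koszul resolution}
For $k\geq0$ put
$$T_k=\bigl(R_{j-1}(g-kj,r+k)\otimes Z_j^{\otimes k}\otimes\sign_k\bigr)_{\Sigma_k}.$$
We view its elements as graphs with $k$ distinguished end blocks, and filter $T_k$ by the excess of the glued graph. The alternating sum of the maps that glue in one of these blocks gives a sequence of filtered complexes
\begin{equation}\label{eq:koszul}
\dots\to T_2\to T_1\to T_0=R_{j-1}(g,r)\to R_j(g,r)\to0.
\end{equation}

\begin{lemma}\label{l:koszul}
The sequence \eqref{eq:koszul} is exact, and it remains exact after applying $\gr$.
\end{lemma}

\begin{proof}
Remove from a graph all its end blocks of loop order $\leq j$, recording their places and loop orders. As a sequence of vector spaces, \eqref{eq:koszul} splits according to what remains. Each summand is obtained by taking coinvariants, under a finite group, of a tensor product over the removed blocks. Before the augmentation, a block of loop order $i<j$ contributes the factor $Y_i/Z_i$, and a block of loop order $j$ contributes the two-term complex $Z_j\hookrightarrow Y_j$. The latter resolves $Y_j/Z_j$, so the sequence is exact.

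Within such a summand, $o$ depends only on the numbers $u$ of the removed blocks. Raising one of them by $1$ changes the parity of its base, and so raises $o$ by $0$ or $2$. By \eqref{eq:ho}, for a fixed number of edges the excess is a nondecreasing function of each $u$.

In each degree of $Y_i$, choose a basis adapted both to $Z_i$ and to the increasing filtration by $u$. Tensor products of these basis vectors span every step of the excess filtration. The tensor product complexes above split into summands indexed by such products, so they remain exact after applying $\gr$.
\end{proof}

\begin{proposition}\label{p:R}
(i) For both families $Z$, the complex $R_j(g,r)$ is acyclic if $r\geq1$, and the projection $C(g,1)\to R_j(g,0)$ is a quasi-isomorphism.

(ii) For $Z=Y'$ one has $\HH^h(R_j(g,r))=0$ for all $h>0$.
\end{proposition}

\begin{proof}
(i) Fix a pin $p$. Let $\rho$ be zero if $p$ is the only pin on a vertex that has a single half-edge. Otherwise let $\rho$ attach a new edge at the vertex of $p$ and move $p$ to its free end. In the first case the edge at $p$ is not the hair, since $(g,r)\neq(0,1)$. So $\partial\rho+\rho\partial=\id$, as in \eqref{eq:sigma}. The operator $\rho$ leaves end blocks intact and descends to $R_j(g,r)$.

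In particular, $T_k$ is acyclic for $k\geq1$. Here the case $(0,1)$ does not occur, because $j<g$ when $r=0$. So $R_{j-1}(g,0)\to R_j(g,0)$ is a quasi-isomorphism by Lemma~\ref{l:koszul}.

\smallskip
(ii) We use induction on $j$. The case $j=0$ is Theorem~\ref{t:pure} for graphs with pins. By Lemma~\ref{l:koszul}, it suffices to prove that
\begin{equation}\label{eq:Tk}
\HH^h(T_k)=0\quad\text{for }h>k.
\end{equation}
Indeed, the resulting long exact sequences build $\HH^h(R_j)$ from subquotients of the groups $\HH^{h+k}(T_k)$.

Filter $T_k$ further by the sum of the numbers $u$ of the $k$ distinguished blocks. In the associated graded complex each $u$ is constant, and hence so is the parity of each $b$. Give the pin of a distinguished block \emph{weight} $2$ if $b$ is even and \emph{weight} $3$ if $b$ is odd. Let it add this weight to the valence of its vertex. The excess of the glued graph is then the excess of the graph with weighted pins plus the numbers
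$$q=\Bigl\lfloor\frac b2\Bigr\rfloor-1+\sum_{v\neq\text{base}}\Bigl(\Bigl\lceil\frac{\val v}2\Bigr\rceil-2\Bigr)$$
of the distinguished blocks.

After both filtrations we therefore obtain, up to coinvariants, tensor products of $\gr R_{j-1}$, filtered using the weighted pins, with $k$ complexes $\gr^uY'_j$. The differential $\varepsilon$ of $\gr^uY'_j$ consists of the contractions that preserve $u$. It raises $q$ by one.

Suppose that some pin has weight $3$. The homotopy $\rho$ for this pin lowers the valence of its old vertex by $2$ and creates a vertex of valence $4$. So it lowers the excess by one, and $\gr R_{j-1}$ is acyclic. If all pins have weight $2$, then $\gr R_{j-1}$ has homology only in $h=0$, by induction. To get \eqref{eq:Tk}, it remains to show that for even $u$ the complex $\gr^uY'_j$ has no homology in degrees $q\geq2$.

Let $q'$ be defined like $q$, with $\lceil b/2\rceil$ in place of $\lfloor b/2\rfloor$. Then $q'=q$ for even $u$, and $q'\leq1$ for small blocks. A contraction raises $q'$ by one unless both ends of the edge have odd valence, in which case it preserves $q'$. If it raises $q'$ and the new $b$ is even, then it preserves $u$.

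Every element of $Y'_j$ has the form $\ell+\partial\ell'$, with $\ell$ and $\ell'$ combinations of small blocks. So it has no terms with $q'>2$. For even $u$, its terms with this value of $u$ and with $q=2$ add up to $\varepsilon\ell''$, where $\ell''$ is the part of $\ell'$ with the same $u$ and with $q=1$. Since $\ell''\in Y'_j$, every element of $\gr^uY'_j$ of degree $2$ is a boundary.
\end{proof}

\subsection{Proof of Theorem~\ref{t:irr}}
Let $G$ be the part of $\GC_d^\irr$ of loop order $g\geq2$. Let $J(Z)\subset P$ be spanned by the graphs with an end block decorated by $Z_i$ for some $i<g$. By \eqref{eq:glue} it is a subcomplex. It is preserved by $\sigma$, it splits as required in Lemma~\ref{l:closed}, and
$$P/(P^\circ+J(Z))=R_{g-1}(g,0),$$
with the excess lowered by one. Put
$$A'=P^\circ/J(Y')^\circ,\qquad A=P^\circ/J(Y)^\circ.$$

We have two quasi-isomorphisms
\begin{equation}\label{eq:two}
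\tau_0A'\hookrightarrow A'\twoheadrightarrow A.
\end{equation}
For the first, apply Lemma~\ref{l:closed} and Proposition~\ref{p:R}(ii). For the second, both complexes $P/J(Z)$ are acyclic by \eqref{eq:sigma}. Their quotients $R_{g-1}(g,0)$ by $A'$ and $A$ receive compatible quasi-isomorphisms from $C(g,1)$, by Proposition~\ref{p:R}(i).

A graph in $P^\circ$ with more than one block has at least two leaves in its tree of blocks. Neither is a bridge, and at most one contains $*$ as a vertex other than its cut vertex. So the graph has an end block of loop order $<g$. Hence $A$ is spanned by the graphs consisting of one block, and \eqref{eq:transfer} induces filtered chain maps
$$t\colon G\to A,\qquad\pi\colon A\to G,\qquad\pi t=(2g-2)\,\id.$$

The restriction of $t$ to $G^\Me$ lifts to $\tau_0A'$. To see this, regard $z\in G^\Me$ as a combination of blocks in $C$. Its differentials in $C$ and in $G$ differ by graphs $L/e$ as in Lemma~\ref{l:cut}, with all valences in $L$ at most $4$. Wherever the mark is placed, such a graph has a small end block of loop order $<g$, and so it vanishes in $A'$. Thus $t$ defines a chain map $t'\colon G^\Me\to\tau_0A'$.

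We obtain a commutative diagram
$$\begin{array}{ccccc}
G^\Me&\xrightarrow{\ t'\ }&\tau_0A'&\xrightarrow{\ \pi\ }&G^\Me\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
G&\xrightarrow{\ t\ }&A&\xrightarrow{\ \pi\ }&G,
\end{array}$$
in which both rows compose to multiplication by $2g-2$. The middle vertical arrow is a quasi-isomorphism by \eqref{eq:two}. So its retract $G^\Me\hookrightarrow G$ is a quasi-isomorphism as well. \qed

\end{document}
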